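\documentclass{article}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\geu}{g_{\mathrm{eucl}}}

\title{Volume growth and ends of manifolds with finite total curvature}
\author{Claude}
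\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on any complete Riemannian manifold of dimension $n\geq3$ with Riemann tensor in $L^{n/2}$, the asymptotic volume ratio exists and equals the sum of $1/|\Gamma|$ over the ends asymptotic to a flat cone $\R^n/\Gamma$. In even dimension, this number is the defect in the Gauss--Bonnet formula along a suitable exhaustion. This extends the formula of Cohn-Vossen, Huber and Hartman for surfaces, with no assumption on the Sobolev constant, the volume of balls, the topology or the pointwise curvature. The proof also gives a Bishop--Gromov inequality and Gromov's almost flat manifold theorem at the critical exponent $n/2$.
\end{abstract}

\section{Introduction}

The total curvature $\int_M|\Riem^g|^{n/2}\,d\vol_g$ of a Riemannian manifold $(M^n,g)$ is unchanged by dilations. Complete manifolds of finite total curvature therefore appear whenever one blows up a sequence of metrics with bounded curvature energy, and one needs to know how they look at infinity. The first questions are how fast the volume grows, what the ends are, and how much of the Gauss--Bonnet integral is lost through them.\\

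In dimension $n=2$, the answers are classical. Cohn-Vossen \cite{CV} proved in 1935 that $\int_MK\leq2\pi\chi(M)$. Huber \cite{Huber} showed in 1957 that a complete surface with integrable curvature has finite topology. The defect was identified by Hartman \cite{Hartman}, Finn \cite{Finn} and Shiohama \cite{Shiohama}:
\begin{align}\label{eq:2d}
\chi(M)-\frac1{2\pi}\int_MK\,d\vol_g=\lim_{R\to\infty}\frac{\vol_gB(o,R)}{\pi R^2}.
\end{align}
The only hypothesis is that $K$ is integrable.\\

In dimensions $n\geq3$, the search for an analogue appears in Yau's list of problems \cite[Problem 11]{Yau}. The results known to us rely on additional structure, of three kinds.
\begin{enumerate}
\item \emph{Pointwise bounds.} Cheeger--Gromov \cite{CG85,CG91} treat manifolds of bounded curvature and finite volume. Bando--Kasue--Nakajima \cite{BKN} and Tian--Viaclovsky \cite{TV} describe the ends when the curvature decays faster than quadratically and the volume of balls is bounded from below.
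\item \emph{Conformal flatness.} The metric is then locally described by one function, see Chang--Qing--Yang \cite{CQY} and Carron--Herzlich \cite{CH}.
\item \emph{An elliptic equation.} For Einstein or Bach-flat metrics, small total curvature gives pointwise bounds, once a Sobolev inequality or a volume bound is available \cite{BKN,TV,Anderson}.
\end{enumerate}
Already the upper bound $\vol_gB(o,R)=O(R^n)$ is a central difficulty in \cite{TV}, and we refer to \cite{Carron} for a survey of this question. The goal of this paper is to remove all the additional assumptions. We denote
\begin{align*}
\V(x,R):=\frac{\vol_gB(x,R)}{|\B_1|\,R^n},
\end{align*}
where $|\B_1|$ is the volume of the Euclidean unit ball. For $n$ even, $\Pf_g$ is the Gauss--Bonnet density, normalized so that its integral over a closed manifold is the Euler characteristic.

\begin{defi}\label{def:ALE}
An end $E$ of $(M,g)$ is asymptotically locally Euclidean (ALE) if, for every $\eta>0$, it has a closed neighbourhood diffeomorphic to $\{z\in\R^n:|z|\geq R\}/\Gamma_E$ on which $|g-\geu|\leq\eta$. Here $R>0$ and $\Gamma_E\subset O(n)$ is a finite group acting freely on $\s^{n-1}$.
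\end{defi}

The group $\Gamma_E$ is the fundamental group of the end, so its order does not depend on $\eta$. The main theorem reads as follows.

\begin{theorem}\label{th:main}
Let $(M^n,g)$ be a complete connected Riemannian manifold with $n\geq3$ and $\Riem^g\in L^{n/2}(M,g)$. Let $o\in M$.
\begin{enumerate}
\item The limit $\V_\infty:=\lim_{R\to\infty}\V(o,R)$ exists, is finite, and satisfies
\begin{align*}
\V_\infty=\sum_{E\text{ ALE end}}\frac1{|\Gamma_E|}.
\end{align*}
\item If $n$ is even, then $M$ has an exhaustion by smooth compact domains $D_j$ such that, for every $j$,
\begin{align}\label{eq:GB}
\chi(D_j)-\int_M\Pf_g=\V_\infty.
\end{align}
\item If $\liminf_{x\to\infty}\V\big(x,\frac12d(o,x)\big)>0$, then $M$ is the union of a compact set and finitely many ALE ends. For $n$ even, \eqref{eq:GB} then holds with $\chi(M)$ in place of $\chi(D_j)$.
\end{enumerate}
\end{theorem}

The exhaustion in \eqref{eq:GB} cannot be avoided, since the topology may be infinite when $n\geq3$. For instance, let $\Sigma$ be an infinite cyclic cover of a closed surface of genus two, and let $t$ be a smoothing of the distance to a point, with bounded derivatives. The metric $g_\Sigma+e^{-2t}g_{\mathbb T^{n-2}}$ has bounded curvature and finite volume.\\

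The obstacle to Theorem \ref{th:main} is the lack of a volume comparison. After the work of Gallot \cite{Gallot} and Yang \cite{Yang}, Petersen--Wei \cite{PW} proved a Bishop--Gromov inequality whose error is controlled by the $L^q$ norm of the negative part of the Ricci tensor, for $q>n/2$. Their constant blows up as $q\to n/2$. We show that the endpoint inequality holds for the full curvature tensor.

\begin{theorem}\label{th:BG}
Let $n\geq3$. There exist $C,\Lambda>0$ depending only on $n$ such that, for every complete $(M^n,g)$, every $x\in M$ and all $0<s<R$,
\begin{align*}
\V(x,R)^{2/n}\leq\V(x,s)^{2/n}+C\,\|\Riem^g\|_{L^{n/2}(B(x,\Lambda R))}.
\end{align*}
\end{theorem}

When the total curvature is small, a volume bound from below at one scale thus propagates to all smaller scales. A bound at all small scales is a standing hypothesis in \cite{Anderson,Streets}.

\begin{remark}
\begin{enumerate}
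\item There is no such inequality with an exponent $q<n/2$, as one sees by joining two copies of $\R^n$ by a small neck.
\item The tensor $\Riem^g$ cannot be replaced by the negative part of the sectional curvature. Consider $dt^2+\psi(t)^2g_{\s^{n-1}}$, where $\psi'$ decreases from $1$ to $\frac13$, stays constant for a long time, and then grows to $\frac23$ at rate $O(1/T)$ over $T$ units of $\log t$. The volume ratio increases by a definite amount. The negative curvature, raised to the power $n/2$, has integral $O(T^{1-n/2})$.
\end{enumerate}
\end{remark}

The same analysis gives the theorem of Gromov and Ruh \cite{Gromov,Ruh} under an $L^{n/2}$ pinching. The earlier pinching theorems at this exponent involve a Ricci bound and the injectivity radius \cite{Gao}, the volume radius \cite{Streets}, or the Sobolev constant \cite{CWY}.

\begin{theorem}\label{th:flat}
Let $n\geq3$. There exists $\eps_*>0$ depending only on $n$ such that every closed connected $(M^n,g)$ with
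\begin{align*}
\mathrm{diam}(M,g)^2\left(\fint_M|\Riem^g|^{n/2}\,d\vol_g\right)^{2/n}\leq\eps_*
\end{align*}
is diffeomorphic to an infranilmanifold.
\end{theorem}

Our starting point is an idea of Martino--Rivi\`ere \cite{MR}, which builds on H\'elein \cite{Helein} and Uhlenbeck \cite{Uhl}. If a metric on a ball is a priori close to $\geu$, then a Coulomb coframe is almost closed. Its approximate primitive is a chart in which the distance to $\geu$ is bounded by the curvature alone. No Sobolev constant or injectivity radius enters this improvement. In \cite{MR}, the curvature is measured in the Lorentz space $L^{(n/2,1)}$. We reach $L^{n/2}$ by choosing the primitive with the theorem of Bourgain--Brezis \cite{BB}.

We apply this to \emph{immersed} Euclidean balls, so that collapsed regions are allowed. Coulomb coframes of overlapping balls differ by an almost constant rotation, so the improved charts can be averaged into a metric $h$ on $M$. It is close to $g$ and almost flat at the scale $\rho$ of the largest immersed ball. Because of the improvement, such a ball stops growing only if it contains a definite amount of curvature, or if it approaches a region where $\rho$ is much smaller. Hence $\rho$ is comparable to a distance function $r$ issued from the places where the curvature concentrates.

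By Laplacian comparison, the flux of $r^{1-n}\nabla r$ almost decreases as $r$ grows. The errors could add up over many scales, and for $n=2$ they do, since the angle of a cone can drift. However, the flux decreases by a definite amount unless the level sets of $r$ are almost round. For $n\geq3$, such level sets are spherical space forms, and their volume is fixed by their fundamental group.\\

Several other ingredients are borrowed. Non-injective charts are used for smoothing in \cite{PWY}, and the count of preimages in Lemma \ref{lm:count} goes back to \cite{CGT}. The continuity of transitions between Coulomb gauges in the critical dimension was observed by Taubes \cite{Taubes}. Lemma \ref{lm:gain} is a simple case of a phenomenon studied by Street--Yao \cite{SY}. Decompositions into necks and bodies appear in \cite{AC}, and the radius of the largest immersed ball is the main tool in Fried's work on similarity manifolds \cite{Fried}.

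\subsubsection*{Organization of the paper.}
Section \ref{sec:prelim} collects the facts that we use on immersed balls, elliptic equations and coframes. The metric $h$ is constructed in Section \ref{sec:smoothing}. The flux estimate is proved in Section \ref{sec:flux}. Section \ref{sec:volume} contains the proofs of Theorems \ref{th:BG} and \ref{th:flat}, and Section \ref{sec:ends} the proof of Theorem \ref{th:main}.

\section{Preliminaries on immersed balls and coframes}\label{sec:prelim}

\emph{Notations:}
\begin{enumerate}
\item Manifolds are smooth, connected, complete and of dimension $n\geq3$. The constants $c,C>0$ depend only on $n$, and $C_\tau$ may also depend on $\tau$. We write $o_t(1)$ for a quantity bounded in absolute value by a function of $(n,t)$ that tends to $0$ with $t$.
\item $\B_s(w)$ is a Euclidean ball, $\B_s=\B_s(0)$, and $B(x,s)$ is a geodesic ball.
\item We fix $p:=2n$. We set $X_0:=L^\infty$ and $X_k:=W^{k,p}$ for $1\leq k\leq15$. On a ball, $X_k$ is an algebra which acts on $W^{k,p}$ by multiplication.
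\end{enumerate}

\subsection{Immersed balls}

A smooth map $\phi$ from a ball of $\R^n$ to $M$ is \emph{almost isometric} if $\frac{10}{11}|v|\leq|d\phi(v)|\leq\frac{11}{10}|v|$ for all $v$. It is a local diffeomorphism, and paths lift uniquely through $\phi$ until they reach the boundary of the ball. Let $\phi\colon\B_s(w)\to M$ and $\phi'\colon\B_{2s}(w')\to M$ be almost isometric with $\phi(w)=\phi'(w')$. By lifting the images of the radii, we obtain a unique smooth map $\gamma$ such that
\begin{align}\label{eq:lift}
\gamma\colon\B_s(w)\to\B_{2s}(w'),\qquad\gamma(w)=w',\qquad\phi'\circ\gamma=\phi.
\end{align}
The next lemma compares averages on $M$ with averages on an immersed ball. The pull-back $\phi^*\lambda$ of a measure is defined through the local inverses of $\phi$.

\begin{lemma}\label{lm:count}
Let $\phi\colon\B_{5s}\to M$ be almost isometric and $B:=B(\phi(0),s)$. For every measure $\lambda\geq0$ on $M$,
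\begin{align*}
c\,s^{-n}\,\phi^*\lambda(\B_{s/2})\leq\frac{\lambda(B)}{\vol(B)}\leq C\,s^{-n}\,\phi^*\lambda(\B_{5s}).
\end{align*}
\end{lemma}
\begin{proof}
Let $m_t(y)$ be the number of preimages of $y$ in $\B_t$, and $m:=\sup_Bm_{2s}$. Two points $y,y'\in B$ are joined by a path of length less than $2s$. Its lifts from distinct points have distinct endpoints, so $m_{2s}(y)\leq m_{5s}(y')$. Since $\phi(\B_{s/2})\subset B$, we get
$\phi^*\lambda(\B_{s/2})\leq m\,\lambda(B)\leq\phi^*\lambda(\B_{5s})$.
The case $\lambda=\vol$ shows that $m\,\vol(B)$ is comparable to $s^n$.
\end{proof}

\subsection{Linear estimates}

We fix $\delta=\delta(n)\in(0,\frac1{100})$ with the following property, which comes from the Euclidean estimate by perturbation. If $g$ is a smooth metric on $\overline\B_1$ with $|g-\geu|\leq\delta$, and $v$ is smooth, vanishes on $\partial\B_1$ and solves $\Delta_gv=\dv_gY+b$, then
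\begin{align}\label{eq:CZ}
\|dv\|_{L^q}\leq C\|Y\|_{L^q}+C\|b\|_{L^{nq/(n+q)}}\qquad\text{for }q\in\{n,p\}.
\end{align}

For an exact $2$-form $\varpi$ on $\B_1$, let $\mathcal P\varpi$ be the $1$-form with $d\mathcal P\varpi=\varpi$, $d^{*_{\geu}}\mathcal P\varpi=0$ and zero normal component on $\partial\B_1$. The operator $\mathcal P$ is bounded from $W^{k,q}$ to $W^{k+1,q}$ for $2\leq q<\infty$, see \cite[Chapter 7]{CDK}.

Bourgain and Brezis \cite{BB} proved that for every $1$-form $\xi\in W^{1,n}(\R^n)$, there is a $1$-form $\xi'$ with $d\xi'=d\xi$ and $\|\xi'\|_{L^\infty}\leq C\|\nabla\xi\|_{L^n}$. We use the following consequence.

\begin{lemma}\label{lm:BB}
Let $\omega$ be a smooth $1$-form on $\overline\B_1$ with $\|d\omega\|_{L^n}\leq\eta$, where $\eta>0$. There is a smooth function $y$ on $\B_{1/2}$ with $|dy-\omega|\leq C\eta$.
\end{lemma}
\begin{proof}
Apply the theorem to an extension $\xi$ of $\mathcal Pd\omega$. Then $\omega-\xi'$ is bounded and closed on $\B_1$, so it is the differential of a Lipschitz function. Since $\omega$ is continuous, a mollification of this function at a small enough scale has the required property.
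\end{proof}

\subsection{Coframes}

We write an orthonormal coframe as a column $\omega$ of $1$-forms. Its connection form is the $\mathfrak{so}(n)$-valued $1$-form $A$ with $d\omega=-A\wedge\omega$. In the basis $\omega$, the coefficients of $A$ are universal linear combinations of those of $d\omega$. The form $dA+A\wedge A$ represents the Riemann tensor. If $P$ takes values in $O(n)$, the connection form $\tilde A$ of $P\omega$ is given by
\begin{align}\label{eq:gauge}
dP=PA-\tilde AP.
\end{align}
We call $\omega$ \emph{Coulomb} if $\dv_gA=0$ for the metric $g=\sum\omega^i\otimes\omega^i$. This condition does not depend on coordinates.

Uhlenbeck's theorem \cite{Uhl} states that a smooth $SO(n)$-connection on $\overline\B_1$, whose curvature has $L^{n/2}$ norm at most $\eps\leq\eps(n)$, satisfies $\|A\|_{W^{1,n/2}}\leq C\eps$ after a change of gauge of class $W^{2,q}$ with $q>n/2$. Approximating this gauge in $C^0\cap W^{1,n}$, we obtain a smooth gauge in which $\|A\|_{L^n}\leq C\eps$.

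\section{Smoothing of a metric by Coulomb coframes}\label{sec:smoothing}

\begin{defi}
Let $\eps>0$. A smooth map $\phi\colon\B_R\to(M,g)$ is $\eps$-admissible if
\begin{align*}
|\phi^*g-\geu|\leq\delta\qquad\text{and}\qquad\big\||\Riem^g|\circ\phi\big\|_{L^{n/2}(\B_R)}\leq\eps.
\end{align*}
We denote by $\rho_\eps(x)\in(0,\infty]$ the supremum of the radii of the $\eps$-admissible maps with $\phi(0)=x$.
\end{defi}

By lifting a geodesic and restricting $\phi$ to a ball centred at its endpoint, we see that $\rho_\eps(y)\geq\rho_\eps(x)-2d(x,y)$. Hence $\rho_\eps$ is either identically infinite, or finite and $2$-Lipschitz. This section is devoted to the following result.

\begin{theorem}\label{th:smoothing}
There exists $\eps_0=\eps_0(n)>0$ such that the following holds for $\eps\in(0,\eps_0)$. Let $\rho\colon M\to(0,\infty)$ be $2$-Lipschitz with $\rho\leq\rho_\eps$. There are a smooth metric $h$ on $M$ and a smooth bundle isometry $T\colon(TM,h)\to(TM,g)$ such that, with $\alpha:=T^{-1}\nabla^gT-\nabla^h$,
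\begin{align*}
&1)\qquad|T-\mathrm{Id}|_g+|h-g|_g\leq C\eps,\\
&2)\qquad|\nabla^j\Riem^h|_h\leq C\eps\,\rho^{-2-j}\quad\text{for }0\leq j\leq12,\\
&3)\qquad\fint_{B(x,c\rho(x))}\Big(|\alpha|^n+|\Riem^g|^{n/2}\Big)\,d\vol_g\leq C\eps^{n/2}\rho(x)^{-n}\quad\text{for all }x\in M.
\end{align*}
\end{theorem}

We shall gain one derivative at a time, in charts of the following type. Throughout the section, $\eta>0$ is smaller than a dimensional constant.

\begin{defi}
A $(k,\eta)$-chart of radius $1$ centred at $x$ is a local diffeomorphism $\phi\colon\B_1\to M$ with $\phi(0)=x$, together with a smooth Coulomb coframe $\omega$ for $\phi^*g$ such that
\begin{align*}
\|\omega-dz\|_{X_k(\B_1)}+\|A\|_{L^n(\B_1)}\leq\eta.
\end{align*}
Charts of radius $R$ are defined by rescaling both $\B_R$ and $g$.
\end{defi}

\subsection{From coframes to charts}

\begin{lemma}\label{lm:Coulomb}
Let $\omega$ be a smooth orthonormal coframe for a metric $g$ on $\overline\B_1$, with $|g-\geu|\leq\delta$ and $\|A\|_{L^n}\leq\eta$. There is a smooth $P\colon\overline\B_1\to SO(n)$ such that $P\omega$ is Coulomb and $\|dP\|_{L^n}\leq C\eta$. If moreover $\|\omega-dz\|_{W^{k,p}}\leq\eta$ with $1\leq k\leq15$, then $\|P-I\|_{W^{k,p}(\B_{1/2})}\leq C\eta$.
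\end{lemma}
\begin{proof}
We use Uhlenbeck's continuity method. Consider the set of $t\in[0,1]$ for which there is a smooth $P$, equal to $I$ on $\partial\B_1$, such that $\|dP\|_{L^n}\leq\sqrt\eta$ and $\tilde A:=tPAP^{-1}-dP\,P^{-1}$ satisfies $\dv_g\tilde A=0$. It contains $0$. Any such $P$ solves
\begin{align}\label{eq:P}
\Delta_gP=t\,\dv_g(PA)-\langle\tilde A,dP\rangle_g,\qquad\|\tilde A\|_{L^n}\leq C\sqrt\eta.
\end{align}
We apply \eqref{eq:CZ} and absorb the last term by H\"older's inequality. This gives $\|dP\|_{L^q}\leq C\|A\|_{L^q}$ for $q\in\{n,p\}$.

With the bound for $q=p>n$, the system \eqref{eq:P} is subcritical. Bootstrapping bounds all the derivatives of $P$ in terms of $\omega$, so our set is closed.

The bound for $q=n$ shows that $\|dP\|_{L^n}<\sqrt\eta$. The linearized operator is $v\mapsto\dv_g(dv-[v,\tilde A])$ with Dirichlet condition, and has index $0$. An element of its kernel satisfies
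\begin{align*}
\|dv\|_{L^2}^2\leq C\|\tilde A\|_{L^n}\|v\|_{L^{2n/(n-2)}}\|dv\|_{L^2}\leq C\sqrt\eta\,\|dv\|_{L^2}^2,
\end{align*}
hence vanishes. By the implicit function theorem in $C^{2,1/2}$ and elliptic regularity, our set is open. Thus it contains $1$.

Under the last assumption, $\|A\|_{W^{k-1,p}}\leq C\eta$, so $\|P-I\|_{W^{1,p}}\leq C\eta$. The interior estimates for \eqref{eq:P} give the higher derivatives.
\end{proof}

The next lemma is the improvement of \cite{MR} at the Lebesgue endpoint: the a priori bound $\delta$ is replaced by $C\eps$.

\begin{lemma}\label{lm:start}
If $R<\rho_\eps(x)$ and $\eps<\eps_0$, there is a $(0,C\eps)$-chart of radius $R/4$ centred at $x$.
\end{lemma}
\begin{proof}
Assume $R=1$, and let $\phi$ be an admissible map of radius larger than $1$ centred at $x$. Uhlenbeck's theorem and Lemma \ref{lm:Coulomb} give a smooth Coulomb coframe $\omega$ for $\phi^*g$ on $\overline\B_1$ with $\|A\|_{L^n}\leq C\eps$. Hence $\|d\omega\|_{L^n}\leq C\eps$. By Lemma \ref{lm:BB}, there is a smooth $y\colon\B_{1/2}\to\R^n$ with $y(0)=0$ and $|dy-\omega|\leq C\eps$. This map is almost isometric, so \eqref{eq:lift} provides $\psi\colon\B_{1/4}\to\B_{1/2}$ with $\psi(0)=0$ and $y\circ\psi=\mathrm{Id}$. In particular $\psi$ is injective, so $\|\psi^*A\|_{L^n}\leq C\eps$. Since $|\psi^*\omega-dz|\leq C\eps$, the pair $(\phi\circ\psi,\psi^*\omega)$ is the required chart.
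\end{proof}

\begin{lemma}\label{lm:gain}
Let $0\leq k\leq14$ and let $\theta$ be a smooth coframe on $\B_1$ with $\|\theta-dz\|_{X_k}+\|d\theta\|_{W^{k,p}}\leq\eta$. Then the metric $\sum\theta^i\otimes\theta^i$ has a $(k+1,C\eta)$-chart of radius $1/8$ centred at $0$.
\end{lemma}
\begin{proof}
We look for a matrix-valued function $H\in W^{k+1,p}(\B_1)$ such that
\begin{align}\label{eq:H}
H\,dz=\mathcal P\big[dH\wedge(dz-\theta)-(I+H)\,d\theta\big].
\end{align}
The bracket is the exact form $d\big(H\,dz-(I+H)\theta\big)$. It is affine in $H$, and both its constant part and its linear part, from $W^{k+1,p}$ to $W^{k,p}$, have norm at most $C\eta$. Hence \eqref{eq:H} has a solution with $\|H\|_{W^{k+1,p}}\leq C\eta$. It satisfies
\begin{align*}
d\big((I+H)\theta\big)=0,\qquad d^{*_{\geu}}(H\,dz)=0.
\end{align*}
This system has smooth coefficients, and its symbol is injective because $\theta$ is close to $dz$. Thus $H$ is smooth in $\B_1$.

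Write $(I+H)\theta=dy$ with $y(0)=0$, so that $\|dy-dz\|_{X_k}\leq C\eta$. As before, $y$ has an inverse $\psi$ on $\B_{1/2}$, and
\begin{align*}
\psi^*\theta=\big((I+H)^{-1}\circ\psi\big)\,dz.
\end{align*}
The map $\psi$ is bi-Lipschitz with $d\psi$ bounded in $X_k$, so composition with $\psi$ is bounded on $W^{k+1,p}$. Therefore $\|\psi^*\theta-dz\|_{W^{k+1,p}}\leq C\eta$. We conclude with Lemma \ref{lm:Coulomb} on $\overline\B_{1/4}$.
\end{proof}

\subsection{Transitions between charts}

The rotation relating two Coulomb coframes has one more derivative than the coframes themselves.

\begin{lemma}\label{lm:transition}
Let $0\leq k\leq14$, let $(\phi,\omega)$ be a $(k,\eta)$-chart of radius $1$, and let $w\in\B_{1/100}$. Let $(\phi',\omega')$ be a $(k,\eta)$-chart centred at $\phi(w)$ with radius in $[\frac9{10},\frac{11}{10}]$. Let $\gamma$ be the lift \eqref{eq:lift} on $\B_{1/8}(w)$ with $\gamma(w)=0$, and write $\gamma^*\omega'=S\omega$ with $S\in O(n)$. Then
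\begin{align*}
\|dS\|_{W^{k,p}(\B_{1/20})}+\|S^{-1}d\gamma-dz\|_{X_k(\B_{1/20})}\leq C\eta.
\end{align*}
\end{lemma}
\begin{proof}
We write $g$ for $\phi^*g$. The lift of $\phi'|_{\B_{1/4}}$ through $\phi$ is a left inverse of $\gamma$, so $\gamma$ is bi-Lipschitz. Hence the connection form $\tilde A=\gamma^*A'$ of $S\omega$ satisfies $\|\tilde A\|_{L^n}\leq C\eta$, and \eqref{eq:gauge} gives $\|dS\|_{L^n}\leq C\eta$. Both $A$ and $\tilde A$ are divergence free for $g$. Therefore
\begin{align}\label{eq:S}
\Delta_gS=\langle dS,A\rangle_g-\langle\tilde A,dS\rangle_g.
\end{align}
Let $\bar S$ be the mean of $S$, so that $\|S-\bar S\|_{L^p}\leq C\eta$. Let $\xi\in C_c^\infty(\B_{1/8}(w))$ equal $1$ on $\B_{1/10}(w)$, and set $v:=\xi(S-\bar S)$. Then $\Delta_gv=\dv_g\big((S-\bar S)d\xi\big)+b$, with
\begin{align*}
|b|\leq C|dS|+C\big(|A|+|\tilde A|\big)\big(|dv|+|S-\bar S|\big).
\end{align*}
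By \eqref{eq:CZ}, $\|dv\|_{L^p}\leq C\eta+C\eta\|dv\|_{L^p}$. Hence $\|dS\|_{L^p(\B_{1/10}(w))}\leq C\eta$.

Write $\omega=W\,dz$ and $\omega'=W'\,dz'$. We have
\begin{align}\label{eq:Dgamma}
D\gamma=(W'\circ\gamma)^{-1}\,S\,W.
\end{align}
Suppose that $1\leq j\leq k$ and that $\gamma$ and $S$ are bounded in $W^{j,p}$, which we know for $j=1$. By \eqref{eq:Dgamma}, $\gamma$ is bounded in $W^{j+1,p}$. Then $A$ and $\tilde A$ have norm at most $C\eta$ in $W^{j-1,p}$. Since $g$ is bounded in $W^{j,p}$, the interior estimates for \eqref{eq:S} give $\|dS\|_{W^{j,p}}\leq C\eta$ on a slightly smaller ball. The estimate on $dS$ follows by induction. The second estimate follows from \eqref{eq:Dgamma}, because $W-I$ and $W'\circ\gamma-I$ have norm at most $C\eta$ in $X_k$.
\end{proof}

\subsection{The averaging argument}

\begin{proof}[Proof of Theorem \ref{th:smoothing}]
We construct metrics $g_0=g,g_1,\dots,g_{15}$ such that $|g_k-g|\leq C\eps$ and $g_k$ has a $(k,C\eps)$-chart of radius $c_k\rho(x)$ centred at each point $x$, with $c_k=c_k(n)\leq\frac1{100}$. For $k=0$, this is Lemma \ref{lm:start}. Assume that $g_k$ is constructed.\\

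\textit{Step 1: Definition of $g_{k+1}$.}\\
Let $R(y):=\frac12c_k\rho(y)$. This function is $\frac1{10}$-Lipschitz for $g_k$. For $y$ close to a given point $x$, we obtain a chart of radius $R(y)$ centred at $y$ by translating and restricting the chart centred at $x$. Using a locally finite Borel partition of $M$, we thus choose $(k,C\eps)$-charts $(\phi_y,\omega_y)$ of radius $R(y)$ that depend measurably on $y$. Their derivatives of any order are bounded locally uniformly in $y$.

For $z'\in\B_{R(y)}$, we identify $T_{\phi_y(z')}M$ with $\R^n$ through $d\phi_y$, and define an endomorphism $T_{y,z'}$ of this space by $\omega_y\circ T_{y,z'}=dz'$. Fix $\beta\in C_c^\infty(\B_{1/1000};[0,1])$ equal to $1$ on $\B_{1/2000}$. We set
\begin{align*}
T_k(x):=\frac1{m(x)}\int_M\ \sum_{\phi_y(z')=x}\beta\Big(\frac{z'}{R(y)}\Big)\,T_{y,z'}\ d\vol_{g_k}(y),\qquad g_{k+1}:=g_k(T_k\,\cdot,T_k\,\cdot),
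\end{align*}
where $m(x)$ is the same integral without the factor $T_{y,z'}$.\\

\textit{Step 2: Expression in a chart.}\\
Let $(\phi,\omega)$ be the chart centred at a point $x_0$, and rescale so that $R(x_0)=1$. For $w\in\B_{1/100}$, let $\gamma_w$ and $S_w$ be given by Lemma \ref{lm:transition} for the chart centred at $\phi(w)$. Fix $z\in\B_{1/200}$. The map $w\mapsto(\phi(w),\gamma_w(z))$ is a bijection
\begin{align*}
\Big\{w\in\B_{1/100}:|\gamma_w(z)|<\tfrac{R(\phi(w))}{1000}\Big\}\longrightarrow\Big\{(y,z'):\phi_y(z')=\phi(z),\ |z'|<\tfrac{R(y)}{1000}\Big\}.
\end{align*}
Indeed, given $(y,z')$, we take the image under $\phi_y$ of the segment from $z'$ to $0$ and lift it through $\phi$, starting at $z$. By uniqueness of lifts, its endpoint is the only $w$ that is sent to $(y,z')$.

For this $w$, we have $\omega\circ T_{y,z'}=S_w^{-1}d\gamma_w$ at $z$. The area formula for $\phi$ now gives, on $\B_{1/200}$,
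\begin{align*}
\theta:=\omega\circ T_k=\int_{\B_{1/100}}\xi_w\,S_w^{-1}d\gamma_w\ d\vol_{\phi^*g_k}(w),\qquad\xi_w(z):=\frac{\beta\big(\gamma_w(z)/R(\phi(w))\big)}{m(\phi(z))},
\end{align*}
and $\int\xi_w\,d\vol_{\phi^*g_k}(w)=1$. The numerator of $\xi_w(z)$ equals $1$ when $|w-z|<\frac1{4000}$, so $m\circ\phi\geq c$. It follows that $T_k$ is smooth and, by Lemma \ref{lm:transition}, that $\xi_w$ and $d\xi_w$ are bounded in $X_k$.\\

\textit{Step 3: Gain of a derivative.}\\
We have
\begin{align*}
\theta-dz&=\int\xi_w\,\big(S_w^{-1}d\gamma_w-dz\big)\,d\vol_{\phi^*g_k}(w),\\
d\theta&=\int\Big[d\xi_w\wedge\big(S_w^{-1}d\gamma_w-dz\big)+\xi_w\,d(S_w^{-1})\wedge d\gamma_w\Big]\,d\vol_{\phi^*g_k}(w).
\end{align*}
Lemma \ref{lm:transition} yields $\|\theta-dz\|_{X_k}+\|d\theta\|_{W^{k,p}}\leq C\eps$ on $\B_{1/200}$. In particular $|T_k-\mathrm{Id}|\leq C\eps$, so $g_{k+1}$ is a metric. Since $\theta$ is orthonormal for $\phi^*g_{k+1}$, Lemma \ref{lm:gain} completes the induction.\\

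\textit{Step 4: Conclusion.}\\
Let $h:=g_{15}$ and $T:=T_0\cdots T_{14}$. We have 1), and 2) follows from $W^{15,p}\subset C^{14}$. In the frame dual to $\theta$, the connection $T_k^{-1}\nabla^{g_k}T_k$ is represented by the connection form $A$ of $\omega$. Hence
\begin{align*}
\big|T_k^{-1}\nabla^{g_k}T_k-\nabla^{g_{k+1}}\big|\circ\phi\leq C\big(|A|+|d\theta|\big),
\end{align*}
which has norm at most $C\eps$ in $L^n(\B_{1/200})$. We apply the second inequality of Lemma \ref{lm:count} and sum over $k$ to get the bound on $\alpha$. The same inequality, for an admissible map, gives the bound on $\Riem^g$.
\end{proof}

\section{Metrics that are almost flat at the scale of a distance function}\label{sec:flux}

In this section, we consider a manifold $(M,h)$, a $1$-Lipschitz function $r\colon M\to(0,\infty)$, a closed set $K\subset M$ and a small number $\kappa>0$ such that
\begin{align}
&|\nabla^j\Riem^h|\leq\kappa^3\,r^{-2-j}\qquad\text{for }0\leq j\leq12,\label{eq:H1}\\
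&\forall x\in M,\ \exists y\in K,\qquad r(x)=r(y)+d(x,y).\label{eq:H2}
\end{align}
Distances and gradients refer to $h$ unless stated otherwise. We denote $d\nu:=r^{-n}d\vol_h$.

\begin{proposition}\label{pr:flux}
For every $\tau>0$ smaller than a dimensional constant, there exists $\kappa=\kappa(n,\tau)\in(0,\tau)$ such that \eqref{eq:H1} and \eqref{eq:H2} imply the following.
\begin{enumerate}
\item There is a smooth function $u$ with $\frac9{10}r\leq e^u\leq\frac{11}{10}r$ such that $\hat h:=e^{-2u}h$ is complete and $|du|_{\hat h}+|\Riem^{\hat h}|_{\hat h}\leq C$. We write $\hat d$, $\hat B(x,t)$ and $\Nb_t(\cdot)$ for the distance, the balls and the closed $t$-neighbourhoods of $\hat h$.
\item There is a locally finite family of disjoint open sets, called necks. The closure of each neck $N$ is diffeomorphic to
\begin{align*}
\{z\in\R^n:e^a\leq|z|\leq e^b\}/\Gamma_N,\qquad a\in\R,\quad a+1<b\leq\infty,
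\end{align*}
where $\Gamma_N\subset O(n)$ is finite and acts freely on $\s^{n-1}$. In these coordinates $e^u=|z|$ and $|h-\geu|=o_\tau(1)$. The level sets of $u$ in $N$ have principal curvatures $(1+o_\tau(1))e^{-u}$.
\item Let $M_0$ be the complement of the necks, $M_1:=\Nb_5(M_0)$, $L:=2|\log\kappa|$ and $U:=\Nb_{L+30}(K)$. For $o\in M$ and $R>0$, let $\zeta:=\big(R-d(o,\cdot)-2r\big)_+$ and $Z_R:=\{\zeta>0\}$. Then
\begin{align}\label{eq:flux}
\int_{Z_R}r\,d\nu+\tau\int_{M_1}\zeta\,d\nu\leq C\,R\ \nu(Z_R\cap U).
\end{align}
\end{enumerate}
\end{proposition}

\subsection{The conformal metric and the defect measure}

Let $F:=r^2/2$. Given $x\in M$, we rescale so that $r(x)=1$, and pull back $h$, $r$ and $F$ to $\B_{1/2}$ by $\exp_x$. We call this the \emph{normal chart} at $x$. By \eqref{eq:H1} and the Jacobi equation, $\|h-\geu\|_{C^{12}(\B_{1/2})}\leq C\kappa$ in this chart. For $w,z\in\B_{1/10}$, let $v_w(z)$ be the initial velocity of the short geodesic that goes from $w$ to $z$ in unit time. As a function of $z$, it differs from $z-w$ by at most $C\kappa$ in $C^{10}$.

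Fix a smooth $\beta\colon[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,\frac1{100}]$. For $z\in\B_{1/20}$, we set
\begin{align}\label{eq:f}
f(z):=\frac{\int\beta\big(|v_w(z)|_h/r(w)\big)\,\Big[F(w)+dF_w\big(v_w(z)\big)+\frac12|v_w(z)|_h^2\Big]\,d\vol_h(w)}{\int\beta\big(|v_w(z)|_h/r(w)\big)\,d\vol_h(w)}.
\end{align}
This formula is invariant under the local isometries \eqref{eq:lift} between normal charts, and it scales like $F$. Hence it defines a smooth function $f$ on $M$. In every normal chart, $\|f\|_{C^{10}(\B_{1/20})}\leq C$. On the support of the weight, the bracket lies between $0.95F(z)$ and $1.05F(z)$. Thus $u:=\frac12\log(2f)$ satisfies item 1, the completeness coming from $r\leq r(o)+d(o,\cdot)$.

The function $\log r$ is $2$-Lipschitz for $\hat d$, and $\nu$ is comparable to $\vol_{\hat h}$. Together with the Bishop--Gromov inequality for $\hat h$, this gives
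\begin{align}\label{eq:doubling}
B\big(x,\tfrac{r(x)}{10}\big)\subset\hat B\big(x,\tfrac12\big),\qquad\hat B(x,t)\subset B\big(x,e^{2t}r(x)\big),\qquad\nu\big(\hat B(x,t)\big)\leq C(n,s,t)\,\nu\big(\hat B(x,s)\big).
\end{align}

\begin{claim}\label{cl:Hess}
On $\Omega:=M\setminus\Nb_L(K)$, we have $|\nabla r|=1$ a.e., and $\nabla^2F\leq(1+C_0\kappa)h$ in the sense of measures, with $C_0=C_0(n)$.
\end{claim}
\begin{proof}
Let $x\in\Omega$ and let $y$ be given by \eqref{eq:H2}. Along a minimizing geodesic from $x$ to $y$, the function $r$ decreases at unit speed. This proves the first assertion. The $\hat h$-length of this geodesic is larger than $L$ and at most $2\log(r(x)/r(y))$. Hence the geodesic has an interior point $x'$ with $r(x')=\kappa r(x)$.

The function $\ell:=r(x')+d(x',\cdot)$ is smooth near $x$, and $\ell\geq r$ with equality at $x$. Between $x'$ and $x$, the sectional curvature is at least $-\kappa\,r(x)^{-2}$ by \eqref{eq:H1}. Moreover $d(x',x)=(1-\kappa)r(x)$. The Hessian comparison theorem gives $\nabla^2(\ell^2/2)\leq(1+C_0\kappa)h$ at $x$. So the inequality for $F$ holds in the barrier sense at every point of $\Omega$, and therefore in the sense of measures.
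\end{proof}

We define two measures on $\Omega$:
\begin{align*}
\sigma:=r^{-n}\big(n\,d\vol_h-\Delta F\big),\qquad\mu:=\sigma+nC_0\kappa\,\nu\geq0.
\end{align*}
Let $\xi$ be Lipschitz with compact support in $\Omega$. Testing $\Delta F$ against $\xi r^{-n}$ and using $|\nabla r|=1$, we find
\begin{align}\label{eq:div}
\int\xi\,d\sigma=\int\langle\nabla\xi,\nabla F\rangle\,d\nu.
\end{align}
The measure $\mu$ detects the failure of $r$ to be the distance to the vertex of a flat cone.

\begin{claim}\label{cl:cone}
Let $t\in[\kappa,1]$. Assume that $\hat B(x,1)\subset\Omega$ and $\mu(\hat B(x,1))\leq t\,\nu(\hat B(x,1))$. In the normal chart at $x$, there is $Q(z)=\frac12|z-z_0|^2$ with $|z_0|=1+o_t(1)$ such that
\begin{align*}
\|F-Q\|_{W^{1,1}(\B_{1/20})}+\|f-Q\|_{C^{10}(\B_{1/40})}\leq Ct.
\end{align*}
\end{claim}
\begin{proof}
By Lemma \ref{lm:count} and \eqref{eq:doubling}, the pull-back of $\mu$ has mass at most $Ct$ in $\B_{1/20}$. The matrix-valued measure $(1+C_0\kappa)h-\nabla^2F$ is nonnegative with trace $r^n\mu$. Hence the Euclidean Hessian of $F-\frac12|z|^2$ has mass at most $Ct$ in $\B_{1/20}$. By the Poincar\'e inequality, $\|F-Q-c_0\|_{W^{1,1}}\leq Ct$ for some bounded $z_0$ and $c_0$.

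We have $|DF|^2=2F+O(\kappa)$ a.e. and $|DQ|^2=2Q$, so $|c_0|\leq Ct$. Since $F$ is Lipschitz and $F(0)=\frac12$, we also get $|z_0|=1+o_t(1)$. Finally, the bracket in \eqref{eq:f} becomes exactly $Q(z)$ if we replace $F$, $h$ and $v_w(z)$ by $Q$, $\geu$ and $z-w$. The error has $C^{10}$ norm in $z$ at most $C\big(\kappa+|F-Q|(w)+|DF-DQ|(w)\big)$. We integrate this in $w$.
\end{proof}

Near such a point, $(\hat h,u)$ is therefore $o_t(1)$-close in $C^{10}$ to $(|z-z_0|^{-2}\geu,\log|z-z_0|)$. This is a piece of the round cylinder $\s^{n-1}\times\R$ with its height function.

\subsection{The necks}

We define the bad set
\begin{align*}
\Bad:=\Nb_{L+3}(K)\cup\Bad',\qquad\Bad':=\Big\{x\notin\Nb_{L+3}(K):\mu\big(\hat B(x,1)\big)>\tau\,\nu\big(\hat B(x,1)\big)\Big\}.
\end{align*}
Outside $\Bad$, Claim \ref{cl:cone} applies with $t=\tau$. There $|du|_{\hat h}=1+o_\tau(1)$, and the level sets of $u$ have sectional curvature $1+o_\tau(1)$ for the metric induced by $\hat h$.

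A \emph{slice} is a connected component of a level set of $u$ that is not contained in $\Nb_{10}(\Bad)$. Since $n-1\geq2$, Myers' argument shows that a slice is a closed hypersurface of diameter at most $4$. In particular, it does not meet $\Nb_6(\Bad)$.

The flow of $\nabla u/|\nabla u|^2$ is defined on a slice for all times in $[-4,4]$. It carries the slice to components of level sets, which are again slices for small times. We flow in both directions for as long as we obtain slices. This sweeps out an open set $N\cong\Sigma\times(a,b)$, on which $u$ is the second coordinate. Two such sets are equal or disjoint, and together they cover $M\setminus\Nb_{10}(\Bad)$. The descending flow lines have finite $h$-length, so $a>-\infty$ by completeness. The hypersurface $\Sigma\times\{a\}$ is not a slice, hence it lies in $\Nb_{10}(\Bad)$.

We call $N$ a \emph{neck} if $b>a+1$. By construction,
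\begin{align}\label{eq:M0}
\Nb_6(\Bad)\subset M_0\subset\Nb_{12}(\Bad),\qquad N\cap\{u<a+1\}\subset M_1\quad\text{for every neck }N.
\end{align}

\begin{proof}[Proof of item 2 of Proposition \ref{pr:flux}]
On a neck, $\hat h=|du|_{\hat h}^{-2}du^2+\hat h_u$, where $\hat h_u$ is a metric on $\Sigma$. Claim \ref{cl:cone} gives the principal curvatures, and shows that $\partial_u\hat h_u=o_\tau(1)$ in $C^5(\hat h_u)$. Let $\tilde\Sigma$ be the universal cover of $\Sigma$ and $\Gamma_N$ its finite deck group. By Klingenberg's injectivity radius estimate and Cheeger--Gromov compactness, each $(\tilde\Sigma,\hat h_u)$ is $o_\tau(1)$-close in $C^5$ to the unit sphere, up to a diffeomorphism.

Hence its Laplacian has exactly $n$ eigenvalues in $(1,n)$, all close to $n-1$. Let $\Pi_u$ be the orthogonal projection onto the sum of their eigenspaces. For any orthonormal basis $Y=(Y^1,\dots,Y^n)$ of this space, $Y/|Y|\colon\tilde\Sigma\to\s^{n-1}$ is a diffeomorphism which preserves the metric up to $o_\tau(1)$. By the resolvent formula, $\Pi_u$ is smooth in $u$, and $\partial_u\Pi_u=o_\tau(1)$ as an operator on $C^{2,1/2}$. We transport a basis by the linear equation
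\begin{align*}
\partial_uY=(\partial_u\Pi_u)Y-\tfrac14\,\Pi_u\big(\mathrm{tr}_{\hat h_u}(\partial_u\hat h_u)\,Y\big).
\end{align*}
Since $\Pi_u(\partial_u\Pi_u)\Pi_u=0$, the solution remains an orthonormal basis of the range of $\Pi_u$. Moreover $|\partial_uY|=o_\tau(1)$. The equation commutes with $\Gamma_N$, so $Y$ is equivariant for an orthogonal representation that does not depend on $u$. The map $z:=e^uY/|Y|$ descends to the required diffeomorphism.

It remains to check local finiteness. Set $v_N:=|\s^{n-1}|/|\Gamma_N|$. A slab $\{t<u<t+1\}$ of $N$ has $\nu$-measure comparable to $v_N$. It has $\hat h$-diameter at most $7$ and contains an $\hat h$-ball of radius $\frac13$. By \eqref{eq:doubling} and the definition of $\Bad'$,
\begin{align}\label{eq:slab}
c\,v_N\leq\nu\big(\hat B(x,1)\big)\leq C\,v_N\quad\text{for }x\in N,\qquad|\sigma|\big(N\cap\{t\leq u\leq t+1\}\big)\leq C\tau\,v_N.
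\end{align}
So each neck that meets $\hat B(y,1)$ occupies a definite fraction of $\hat B(y,10)$, and there are finitely many of them.
\end{proof}

The lower bound $\sigma\geq-C\kappa\nu$ allows a loss proportional to the length of a neck. The next claim shows that the loss does not depend on the length.

\begin{claim}\label{cl:neck}
For every neck $N$ and every finite $b'\in(a,b]$, we have $\sigma(N\cap\{u<b'\})\geq-o_\kappa(1)\,v_N$.
\end{claim}
\begin{proof}
Cut $N\cap\{u<b'\}$ into consecutive slabs of width $4$ and one remaining slab of smaller width. On any one of them, a function with values in $[0,1]$ has $\sigma$-integral at least $-C\kappa v_N$. Call a slab of width $4$ negative if its $\sigma$-measure is negative. If at most one slab is negative, we are done.

Consider a negative slab, with middle level $t$. Its $\mu$-measure is at most $C\kappa v_N$. By \eqref{eq:slab}, Claim \ref{cl:cone} applies with parameter $C\kappa$ at every point of $N$ where $|u-t|\leq\frac12$. The slices in this range are then $o_\kappa(1)$-close to round, so their universal covers have volume $|\s^{n-1}|+o_\kappa(1)$. Their fundamental group is $\Gamma_N$. Hence $\nu(N\cap\{|u-t|<\frac12\})=(1+o_\kappa(1))v_N$.

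By Claim \ref{cl:cone} and Lemma \ref{lm:count}, the function $\langle\nabla u,\nabla F\rangle=\langle\nabla f,\nabla F\rangle/(2f)$ differs from $1$ by $o_\kappa(1)$ in mean on each ball $B(x,r(x)/200)$ centred in this range. Covering the range by such balls with bounded overlap, we obtain
\begin{align*}
\Phi(t):=\int_{N\cap\{|u-t|<1/2\}}\langle\nabla u,\nabla F\rangle\,d\nu=\big(1+o_\kappa(1)\big)\,v_N.
\end{align*}

Let $t_1<t_2$ be the middle levels of the first and last negative slabs. Let $\xi$ be the piecewise affine function of $u$ on $N$ that equals $1$ on $[t_1+\frac12,t_2-\frac12]$ and vanishes outside $[t_1-\frac12,t_2+\frac12]$. By \eqref{eq:div},
\begin{align*}
\int\xi\,d\sigma=\Phi(t_1)-\Phi(t_2)=o_\kappa(1)\,v_N.
\end{align*}
On $N\cap\{u<b'\}$, the function $1-\xi$ is supported in these two slabs, the remaining slab, and non-negative slabs on which it equals $1$. Its $\sigma$-integral is thus at least $-C\kappa v_N$.
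\end{proof}

\subsection{The flux estimate}

\begin{proof}[Proof of item 3 of Proposition \ref{pr:flux}]
Let $\varphi:=\min\{1,(\hat d(\cdot,K)-L-1)_+\}$. It is supported in $\Omega$ and equals $1$ on the necks. We consider the finite quantities
\begin{align*}
\mathsf I:=\int_{Z_R}r\,d\nu,\qquad\mathsf J:=\int_{M_1}\zeta\,d\nu,\qquad\mathsf G:=\int_{M_0}\varphi\zeta\,d\mu,\qquad\mathsf S:=R\,\nu(Z_R\cap U).
\end{align*}
The function $\zeta$ is $3$-Lipschitz, and $r,\zeta\leq R$ on $Z_R$.\\

\textit{Step 1: The balance of flux.}\\
Almost everywhere on $Z_R\cap\Omega$, we have $\langle\nabla\zeta,\nabla F\rangle\leq r-2r=-r$. We also have $|\langle\nabla\varphi,\nabla F\rangle|\leq2\cdot\mathbf 1_U$. By \eqref{eq:div}, $\int\varphi\zeta\,d\sigma\leq-\mathsf I+C\mathsf S$. We split this integral between $M_0$ and the necks:
\begin{align}\label{eq:step1}
\mathsf I+\mathsf G+\sum_N\int_N\zeta\,d\sigma\leq C\mathsf S+C\kappa\,\mathsf J.
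\end{align}

\textit{Step 2: Estimate of $\mathsf J$.}\\
Let $(x_i)$ be a maximal $2$-separated subset of $(\Bad',\hat d)$. The balls $\hat B_i:=\hat B(x_i,1)$ are disjoint, lie in $M_0\cap\{\varphi=1\}$, and satisfy $\tau\nu(\hat B_i)\leq\mu(\hat B_i)$. By \eqref{eq:M0}, every $x\in M_1\setminus U$ belongs to some $\hat B(x_i,20)$. Then $\zeta(x)\leq\inf_{\hat B_i}\zeta+Cr(x)$ by \eqref{eq:doubling}. We integrate over $Z_R\cap M_1\setminus U$ and use \eqref{eq:doubling} again:
\begin{align}\label{eq:step2}
\mathsf J\leq\mathsf S+C\,\mathsf I+C\sum_i\nu(\hat B_i)\inf_{\hat B_i}\zeta\leq\mathsf S+C\,\mathsf I+C\tau^{-1}\mathsf G.
\end{align}

\textit{Step 3: Contribution of the necks.}\\
Let $\zeta_N$ be the value of $\zeta$ at a point of the boundary $\Sigma\times\{a\}$ of a neck $N$. By item 2, $|\zeta-\zeta_N|\leq C_1e^u$ on $N$, with $C_1=C_1(n)$. Let $b':=\min\{b,\log(\zeta_N/2C_1)\}\in[-\infty,\infty)$. We set $N':=N\cap\{u<b'\}$ if $b'>a+1$, and $N':=\emptyset$ otherwise. In both cases $\zeta\leq Cr$ on $N\setminus N'$, so
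\begin{align*}
\int_{N\setminus N'}\zeta\,d\sigma\geq-C\kappa\int_{N\cap Z_R}r\,d\nu.
\end{align*}
Suppose that $N'\neq\emptyset$. On $N'$, we have $\zeta\geq\zeta_N/2>0$. Hence $N'\subset Z_R$, and $\zeta_Nv_N\leq C\int_{N\cap M_1}\zeta\,d\nu$ by \eqref{eq:M0}. Claim \ref{cl:neck} and \eqref{eq:slab} give
\begin{align*}
\int_{N'}\zeta\,d\sigma\geq\zeta_N\,\sigma(N')-C_1\int_{N'}e^u\,d|\sigma|\geq-o_\kappa(1)\int_{N\cap M_1}\zeta\,d\nu-C\tau\int_{N'}r\,d\nu.
\end{align*}
Since $\kappa<\tau$, summing over the necks yields
\begin{align}\label{eq:step3}
\sum_N\int_N\zeta\,d\sigma\geq-C\tau\,\mathsf I-o_\kappa(1)\,\mathsf J.
\end{align}

\textit{Step 4: Conclusion.}\\
For $\tau$ smaller than a dimensional constant, \eqref{eq:step1} and \eqref{eq:step3} give $\mathsf I+\mathsf G\leq C\mathsf S+o_\kappa(1)\mathsf J$. With \eqref{eq:step2}, we obtain $\mathsf I+\tau\mathsf J\leq C\mathsf S+o_\kappa(1)\mathsf J$. We choose $\kappa$ so that the last coefficient is at most $\tau/2$.
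\end{proof}

\section{Volume comparison and pinching}\label{sec:volume}

We now combine the two previous sections. Fix a small $\tau$, let $\kappa$ be given by Proposition \ref{pr:flux}, and let $\eps:=c\kappa^3$ with $c$ small. Given $(M,g)$ and $o\in M$, we set $\rho:=\rho_\eps$ if this function is finite, and $\rho:=1+d_g(o,\cdot)$ otherwise. Let $h$ be the metric of Theorem \ref{th:smoothing}, and
\begin{align}\label{eq:r}
r(x):=\min_{y\in M}\big(40\rho(y)+d_h(x,y)\big),\qquad K:=\{r=40\rho\}.
\end{align}
The function $r$ is $1$-Lipschitz for $h$, and $\rho/3\leq r\leq40\rho$. Hence \eqref{eq:H1} holds. If $y$ achieves the minimum in \eqref{eq:r}, then $r(x)\leq r(y)+d_h(x,y)\leq40\rho(y)+d_h(x,y)=r(x)$. So $y\in K$ and \eqref{eq:H2} holds. The right-hand side of \eqref{eq:flux} is controlled by the curvature of $g$.

\begin{lemma}\label{lm:source}
If $\rho_\eps$ is finite, then for every $R>0$,
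\begin{align*}
\nu(Z_R\cap U)\leq C_\tau\int_{B_g(o,C_\tau R)}|\Riem^g|^{n/2}\,d\vol_g.
\end{align*}
\end{lemma}
\begin{proof}
Let $y\in K$ and $B_y:=B_h(y,r(y)/10)$. On $\B_{r(y)/2}$, the map $\phi:=\exp^h_y$ satisfies $|\phi^*g-\geu|\leq C\kappa\leq\delta$. Its restriction to the ball of radius $r(y)/20=2\rho_\eps(y)$ is not admissible. So it violates the curvature condition, and Lemma \ref{lm:count} gives
\begin{align}\label{eq:source}
\int_{B_y}|\Riem^g|^{n/2}\,d\vol_g\geq c\,\eps^{n/2}\,\nu(B_y).
\end{align}
Let $(y_i)$ be a maximal $1$-separated subset of $K\cap\Nb_{L+30}(Z_R)$ for $\hat d$. The balls $\hat B(y_i,L+32)$ cover $Z_R\cap U$. By \eqref{eq:doubling}, the balls $B_{y_i}$ are disjoint, lie in $B_g(o,C_\tau R)$, and satisfy $\nu(\hat B(y_i,L+32))\leq C_\tau\nu(B_{y_i})$. We sum \eqref{eq:source} over $i$.
\end{proof}

We deduce that a ball whose total curvature is small compared to its volume ratio is covered by an almost Euclidean ball.

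\begin{proposition}\label{pr:epsreg}
There exist $\eps_1\in(0,\eps_0)$ and $\Lambda_1\geq1$ depending only on $n$ such that
\begin{align*}
\rho_{\eps_1}(o)\leq R\qquad\Longrightarrow\qquad\V(o,R)\leq C\int_{B(o,\Lambda_1R)}|\Riem^g|^{n/2}\,d\vol_g.
\end{align*}
\end{proposition}
\begin{proof}
Fix $\tau=\tau(n)$ and let $\eps_1$ be the corresponding $\eps$. On $B_g(o,R)$, we have $d_h(o,\cdot)\leq2R$ and $r\leq42R$. Hence $B_g(o,R)\subset Z_{100R}$, and
\begin{align*}
R^{1-n}\,\vol_gB_g(o,R)\leq C\int_{Z_{100R}}r\,d\nu.
\end{align*}
We conclude with \eqref{eq:flux} and Lemma \ref{lm:source}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:BG}]
Let $\Lambda:=100\Lambda_1$, and define $\eta$ by $\|\Riem^g\|_{L^{n/2}(B(x,\Lambda R))}=\eta\,\V(x,R)^{2/n}$. There is nothing to prove if $\eta$ is larger than a dimensional constant, and the case $\eta=0$ is classical. So we assume that $\eta>0$ is small.

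Since $\V(x,100R)\geq100^{-n}\V(x,R)$, Proposition \ref{pr:epsreg} gives an $\eps_1$-admissible map $\phi\colon\B_{100R}\to M$ centred at $x$. By Lemma \ref{lm:count},
\begin{align*}
\int_{\B_{10R}}|\Riem^g|^{n/2}\circ\phi\ dz\leq CR^n\fint_{B(x,20R)}|\Riem^g|^{n/2}\,d\vol_g\leq C\eta^{n/2}.
\end{align*}
Thus $\rho_{C\eta}(x)\geq10R$. We apply Theorem \ref{th:smoothing} with the parameter $C\eta$ and the function $\min\{\rho_{C\eta},10R\}$, which is at least $2R$ on $B(x,4R)$. We obtain a metric $h$ with $|h-g|\leq C\eta$ on $M$ and $|\Riem^h|\leq C\eta R^{-2}$ on $B(x,4R)$. The classical Bishop--Gromov inequality for $h$ gives $\V(x,s)\geq(1-C\eta)\V(x,R)$. Hence
\begin{align*}
\V(x,s)^{2/n}\geq\V(x,R)^{2/n}-C\eta\,\V(x,R)^{2/n},
\end{align*}
which is the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Let $D$ be the diameter and $R:=c\,\eps_*^{-1/2}D$. For $\eps_*$ small, $R>D$. Then $\V(x,R)=\vol_g(M)/(|\B_1|R^n)$ for all $x$, while the total curvature is at most $c^n\,\vol_g(M)/R^n$. If $c$ is small, Proposition \ref{pr:epsreg} shows that $\rho_{\eps_1}>R$ everywhere. Theorem \ref{th:smoothing} with $\rho\equiv R$ gives a metric $h$ with $\mathrm{diam}(M,h)^2\sup|\Riem^h|\leq C\eps_*$. By \cite{Gromov,Ruh}, a closed manifold for which this quantity is below a dimensional constant is diffeomorphic to an infranilmanifold.
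\end{proof}

\section{Application to manifolds of finite total curvature}\label{sec:ends}

In this section, we prove Theorem \ref{th:main}. We may assume that $M$ is not compact. We use the objects of Section \ref{sec:volume} for an arbitrary small $\tau$.

We have $\nu(U)<\infty$. This follows from Lemma \ref{lm:source} if $\rho_\eps$ is finite. Otherwise $K=\{o\}$ and $U$ is compact. We divide \eqref{eq:flux} by $R$ and let $R\to\infty$. By monotone convergence and \eqref{eq:M0},
\begin{align}\label{eq:finite}
\nu(M_1)<\infty,\qquad\sum_N\frac1{|\Gamma_N|}\leq C\,\nu(M_1)<\infty.
\end{align}
We call a neck \emph{infinite} if $b=\infty$. Its closure has compact boundary and is a neighbourhood of exactly one end of $M$.

\subsection{The asymptotic volume ratio}

\begin{proof}[Proof of item 1 of Theorem \ref{th:main}]
For $R\geq r(o)$, we have $r\leq3R$ on $B_R:=B_g(o,R)$. By \eqref{eq:finite} and dominated convergence,
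\begin{align*}
R^{-n}\,\vol_g(M_0\cap B_R)\leq C\int_{M_0\cap B_R}\Big(\frac rR\Big)^n\,d\nu\xrightarrow[R\to\infty]{}0.
\end{align*}
For a neck $N$, consider the ratio $\vol_g(N\cap B_R)/(|\B_1|R^n)$. By item 2 of Proposition \ref{pr:flux}, it is at most $C/|\Gamma_N|$, which is summable over $N$. It tends to $0$ if $N$ is finite. If $N$ is infinite, its upper and lower limits are $(1+o_\tau(1))/|\Gamma_N|$. Therefore, the upper and lower limits of $\V(o,R)$ are both equal to
\begin{align}\label{eq:AVR}
\big(1+o_\tau(1)\big)\sum_{N\text{ infinite}}\frac1{|\Gamma_N|}.
\end{align}
For the same reasons, every Borel set $E\subset M$ satisfies
\begin{align}\label{eq:density}
\limsup_{R\to\infty}R^{-n}\,\vol_g(E\cap B_R)\leq C\sum_{N:\ N\cap E\text{ unbounded}}\frac1{|\Gamma_N|}.
\end{align}

Suppose that an end has a closed neighbourhood $E$ which is bi-Lipschitz to the exterior of a ball in a flat cone. The left-hand side of \eqref{eq:density} is then positive. So some infinite neck has unbounded intersection with $E$, and it defines the same end.

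This applies to the ALE ends, and also to the infinite necks obtained from any other value of $\tau$. Hence the set of ends defined by infinite necks contains the ALE ends and does not depend on $\tau$. Since $|g-\geu|=o_\tau(1)$ on a neck, all these ends are ALE. The sum in \eqref{eq:AVR} is thus the finite sum $\sum_E1/|\Gamma_E|$, and we let $\tau\to0$.
\end{proof}

\subsection{The Gauss--Bonnet defect}

We use the chopping theorem of Cheeger--Gromov \cite{CG91} for the metric $\hat h$, which is complete with bounded curvature. It states that any closed set $Y$ is contained in a smooth closed domain $D'\subset\Nb_1(Y)$ whose boundary has second fundamental form at most $C$ and area at most $C\,\vol_{\hat h}(\Nb_1(Y)\setminus Y)$.

\begin{proof}[Proof of item 2 of Theorem \ref{th:main}]
\textit{Step 1: Choice of a domain.}\\
Let $R$ be large, and let $\mathcal F$ be the finite set of necks whose closure meets $\overline{B_R}$. The set
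\begin{align*}
Y:=\big(M_0\cap\overline{B_R}\big)\cup\bigcup_{N\in\mathcal F}\overline N
\end{align*}
is closed and contains $B_R$. Its boundary is a compact subset of $M_0\setminus B_R$. By \eqref{eq:finite},
\begin{align*}
m_R:=\nu\big(\Nb_3(M_0\setminus B_R)\big)\xrightarrow[R\to\infty]{}0.
\end{align*}
Let $D'$ be given by the chopping theorem. We remove from $D'$ the part $\{u>t\}$ of each infinite neck of $\mathcal F$, with $t$ very large. We obtain a smooth compact domain $D\supset B_R$. Its boundary consists of $\partial D'$ and one slice in each of these necks. By \eqref{eq:slab},
\begin{align}\label{eq:layer}
\nu\big(\Nb_2(\partial D)\big)\leq m_R+C\,\V_\infty.
\end{align}

\textit{Step 2: The formula for $h$.}\\
By Chern's theorem \cite{Chern}, $\chi(D)-\int_D\Pf_h$ is the integral over $\partial D$ of a universal polynomial in $\Riem^h$ and the second fundamental form, which scales like $(\text{length})^{1-n}$. On $\partial D'$, the second fundamental form for $h$ is at most $C/r$, because $|du|_{\hat h}\leq C$. So $\partial D'$ contributes at most $Cm_R$ in absolute value. A Euclidean sphere contributes $1$. By \eqref{eq:H1} and item 2 of Proposition \ref{pr:flux}, the slice in $N$ therefore contributes $(1+o_\tau(1))/|\Gamma_N|$. For $R$ large enough in terms of $\tau$, we get
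\begin{align}\label{eq:GBh}
\Big|\chi(D)-\int_D\Pf_h-\V_\infty\Big|\leq o_\tau(1)\,(1+\V_\infty).
\end{align}

\textit{Step 3: Comparison of $g$ and $h$.}\\
The connections $\nabla^h$ and $\nabla^h+\alpha=T^{-1}\nabla^gT$ both preserve $h$, and their Euler forms are $\Pf_h$ and $\Pf_g$. (If $M$ is not orientable, the forms are twisted by the orientation bundle.) The curvature of $\nabla^h+s\alpha$ is the convex combination of their curvatures minus $s(1-s)\,\alpha\wedge\alpha$. The Chern--Weil transgression thus gives
\begin{align*}
\Pf_g-\Pf_h=d\Xi,\qquad|\Xi|\leq C|\alpha|\big(|\Riem^g|+|\Riem^h|+|\alpha|^2\big)^{\frac n2-1}.
\end{align*}
By Theorem \ref{th:smoothing} and H\"older's inequality, the mean of $|\Xi|$ on $B(x,c\rho(x))$ is at most $C\eps\,r(x)^{1-n}$.

Let $\xi:=(1-\hat d(\cdot,D))_+$, so that $|d\xi|\leq2/r$. We cover $\Nb_1(\partial D)$ by such balls with bounded overlap, and obtain
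\begin{align*}
\Big|\int_M\xi\,\Pf_g-\int_D\Pf_h\Big|\leq C\int_M|d\xi|\,|\Xi|\,d\vol_h+\int_{\Nb_1(\partial D)}|\Pf_h|\leq C\eps\,\nu\big(\Nb_2(\partial D)\big).
\end{align*}
The density $\Pf_g$ is integrable and $\xi=1$ on $B_R$. With \eqref{eq:layer} and \eqref{eq:GBh}, we obtain for $R$ large
\begin{align*}
\Big|\chi(D)-\int_M\Pf_g-\V_\infty\Big|\leq o_\tau(1)\,(1+\V_\infty).
\end{align*}

\textit{Step 4: Conclusion.}\\
The number $\int_M\Pf_g+\V_\infty$ does not depend on $\tau$, and it is arbitrarily close to an integer. So it is an integer. For $\tau$ small and all large $R$, it equals $\chi(D)$. The domains $D$ contain $B_R$, so we can extract an exhaustion from them.
\end{proof}

\begin{proof}[Proof of item 3 of Theorem \ref{th:main}]
Suppose that there are points $x_j\in M_0$ with $R_j:=d(o,x_j)\to\infty$. Let $\eta>0$. By \eqref{eq:finite} and \eqref{eq:density}, there are finitely many infinite necks whose complement $E$ satisfies $\vol_g(E\cap B_{2R_j})\leq\eta R_j^n$ for $j$ large. The boundary of $E$ is compact and $x_j\in E$. Hence $B(x_j,R_j/2)\subset E\cap B_{2R_j}$ for $j$ large. This shows that $\V(x_j,R_j/2)\to0$, contrary to the assumption.

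Thus $M_0$ is compact. The closure of every neck meets $M_0$, so there are finitely many necks, and the complement of the infinite ones is compact. For $R$ large, we then have $Y=M$ in the previous proof. The domain $D$ is a deformation retract of $M$, and $\chi(D)=\chi(M)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Anderson} M. T. Anderson. Orbifold compactness for spaces of Riemannian metrics and applications. \emph{Math. Ann.} 331, 2005.
\bibitem{AC} M. T. Anderson and J. Cheeger. Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded. \emph{Geom. Funct. Anal.} 1, 1991.
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima. On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth. \emph{Invent. Math.} 97, 1989.
\bibitem{BB} J. Bourgain and H. Brezis. New estimates for elliptic equations and Hodge type systems. \emph{J. Eur. Math. Soc.} 9, 2007.
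\bibitem{Carron} G. Carron. Euclidean volume growth for complete Riemannian manifolds. \emph{Milan J. Math.} 88, 2020.
\bibitem{CH} G. Carron and M. Herzlich. The Huber theorem for non-compact conformally flat manifolds. \emph{Comment. Math. Helv.} 77, 2002.
\bibitem{CQY} S.-Y. A. Chang, J. Qing and P. Yang. On the Chern--Gauss--Bonnet integral for conformal metrics on $\R^4$. \emph{Duke Math. J.} 103, 2000.
\bibitem{CG85} J. Cheeger and M. Gromov. On the characteristic numbers of complete manifolds of bounded curvature and finite volume. In \emph{Differential Geometry and Complex Analysis}, Springer, 1985.
\bibitem{CG91} J. Cheeger and M. Gromov. Chopping Riemannian manifolds. In \emph{Differential Geometry}, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991.
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.} 17, 1982.
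\bibitem{CWY} E. Chen, G. Wei and R. Ye. Ricci flow and Gromov almost flat manifolds. arXiv preprint, 2022.
\bibitem{Chern} S.-S. Chern. On the curvatura integra in a Riemannian manifold. \emph{Ann. of Math.} 46, 1945.
\bibitem{CV} S. Cohn-Vossen. K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen. \emph{Compositio Math.} 2, 1935.
\bibitem{CDK} G. Csat\'o, B. Dacorogna and O. Kneuss. \emph{The Pullback Equation for Differential Forms}. Birkh\"auser, 2012.
\bibitem{Finn} R. Finn. On a class of conformal metrics, with application to differential geometry in the large. \emph{Comment. Math. Helv.} 40, 1965.
\bibitem{Fried} D. Fried. Closed similarity manifolds. \emph{Comment. Math. Helv.} 55, 1980.
\bibitem{Gallot} S. Gallot. Isoperimetric inequalities based on integral norms of Ricci curvature. \emph{Ast\'erisque} 157--158, 1988.
\bibitem{Gao} L. Z. Gao. Convergence of Riemannian manifolds; Ricci and $L^{n/2}$-curvature pinching. \emph{J. Differential Geom.} 32, 1990.
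\bibitem{Gromov} M. Gromov. Almost flat manifolds. \emph{J. Differential Geom.} 13, 1978.
\bibitem{Hartman} P. Hartman. Geodesic parallel coordinates in the large. \emph{Amer. J. Math.} 86, 1964.
\bibitem{Helein} F. H\'elein. \emph{Harmonic Maps, Conservation Laws and Moving Frames}. Cambridge University Press, 2002.
\bibitem{Huber} A. Huber. On subharmonic functions and differential geometry in the large. \emph{Comment. Math. Helv.} 32, 1957.
\bibitem{MR} D. Martino and T. Rivi\`ere. Construction of harmonic coordinates for weak immersions. arXiv preprint, October 2025.
\bibitem{PW} P. Petersen and G. Wei. Relative volume comparison with integral curvature bounds. \emph{Geom. Funct. Anal.} 7, 1997.
\bibitem{PWY} P. Petersen, G. Wei and R. Ye. Controlled geometry via smoothing. \emph{Comment. Math. Helv.} 74, 1999.
\bibitem{Ruh} E. Ruh. Almost flat manifolds. \emph{J. Differential Geom.} 17, 1982.
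\bibitem{Shiohama} K. Shiohama. Total curvatures and minimal areas of complete open surfaces. \emph{Proc. Amer. Math. Soc.} 94, 1985.
\bibitem{SY} B. Street and L. Yao. Improving the regularity of vector fields. \emph{J. Funct. Anal.} 283, 2022.
\bibitem{Streets} J. Streets. A concentration-collapse decomposition for $L^2$ flow singularities. arXiv:1311.0961.
\bibitem{Taubes} C. H. Taubes. Path-connected Yang--Mills moduli spaces. \emph{J. Differential Geom.} 19, 1984.
\bibitem{TV} G. Tian and J. Viaclovsky. Bach-flat asymptotically locally Euclidean metrics. \emph{Invent. Math.} 160, 2005.
\bibitem{Uhl} K. Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.} 83, 1982.
\bibitem{Yang} D. Yang. Convergence of Riemannian manifolds with integral bounds on curvature, I and II. \emph{Ann. Sci. \'Ecole Norm. Sup.} 25, 1992.
\bibitem{Yau} S.-T. Yau. Problem section. In \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102, 1982.
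\end{thebibliography}
\end{document}
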